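\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathfrak{N}}
\def\s{\mathfrak{s}}
\def\g{\mathfrak{g}}
\def\CB{\mathfrak{B}(p)}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\dv{\operatorname{div}}
\def\ad{\operatorname{ad}}
\def\gr{\operatorname{gr}}
\def\E{\mathsf{E}}
\def\Hm{\mathsf{H}}
\def\pa{\partial}
\def\la{\lambda}
\def\PF{\noindent{\it Proof.}\ \ }
\def\QED{\hfill$\Box$\medskip}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{clai}{Claim}

\begin{document}

\begin{center}
{\bf\Large A new series of simple linearly compact Lie superalgebras and simple conformal superalgebras of Block type}
\end{center}
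\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize
\noindent{\bf Abstract.}
For every even $m\ge2$ we construct a simple infinite-dimensional linearly compact Lie superalgebra $\N(m)$ that is not isomorphic to any member of the ten series, nor to any of the five exceptional superalgebras, in Kac's classification of 1998. That classification is therefore incomplete. The superalgebra $\N(m)$ is a filtered deformation of $SKO(m,m+1;1)$, and we determine all simple filtered deformations of the superalgebras $SKO(m,m+1;\beta)$ in the principal grading. As an application, we obtain finite simple Lie conformal superalgebras in $m$ variables whose annihilation superalgebras lie outside Kac's list. We also obtain simple Lie conformal superalgebras of growth $m-1$ containing all the Lie conformal algebras $\CB$ of Block type.

\medskip
\noindent{\bf Key words:} linearly compact Lie superalgebra; filtered deformation; Lie conformal superalgebra; Lie conformal algebras of Block type

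\noindent{\it Mathematics Subject Classification (2020):} 17B65; 17B66; 17B69; 17B70.
\par}

\section{Introduction}

Finite simple Lie conformal algebras are classified by passing to their annihilation algebras, which are linearly compact, and appealing to Cartan's list $W_m,S_m,H_m,K_m$. This was done in \cite{DK} for one variable and in \cite{BDK} for several. In the super case, Cartan's list is replaced by Kac's list \cite{K98} of simple infinite-dimensional linearly compact Lie superalgebras, which has ten series and five exceptional members. This list underlies the classification of finite simple Lie conformal superalgebras \cite{FK} and of primitive Lie superalgebras \cite{CaK}, as well as the study of conformal superalgebras in several variables \cite{CCK}.

For infinite conformal algebras, Kac \cite{K97} asked for a classification of the simple ones of finite growth. Basic examples come from the Lie conformal algebras $\CB$ of Block type studied by Su, Xia and Yuan \cite{SXY}. Here $p\ne0$, and $\CB$ has a $\C[\pa]$-basis $\{L_i\mid i\in\Z_+\}$ with
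\begin{equation}\label{block}
[L_i\,{}_\la\,L_j]=\big((i+p)\pa+(i+j+2p)\la\big)L_{i+j}.
\end{equation}
Related simple algebras appear in \cite{SYue,HPC}, and super extensions in \cite{CHS,X}. The annihilation algebra of $\CB$ consists of vector fields in two variables. Simple superalgebras of vector fields in two or more even variables are thus a natural source of simple conformal superalgebras of finite growth, and one would like to know them all.

In this paper we show that Kac's list does not contain them all. Let $m\ge2$ be even, let $\cO=\C[[x_1,\dots,x_m]]$ and $D_i=\pa/\pa x_i$, and let $\Lambda=\bigoplus_k\Lambda^k$ be the exterior algebra on $\xi_1,\dots,\xi_m$. Put
$$
\dv=\sum_{i=1}^m D_i\frac{\pa}{\pa\xi_i},\qquad \Xi=\xi_1\cdots\xi_m .
$$
Let $\N(m)=\bigoplus_{k=0}^m\N_k$, where $\N_k=\cO\otimes\Lambda^k$ has parity $k+1$. We identify $\N_1$ with $W_m$ via $\xi_i\leftrightarrow D_i$. The bracket is $[P,Q]=[P,Q]_0+[P,Q]_1$. For $P\in\N_k$, $Q\in\N_l$ and $c=m+2-k-l$, its first part is
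\begin{equation}\label{br0}
[P,Q]_0=(-1)^{k+1}\Big(\dv(PQ)-\frac{c\,\dv(P)\,Q}{m+1-k}-(-1)^k\frac{c\,P\dv(Q)}{m+1-l}\Big).
\end{equation}
The only nonzero components of the second part are
\begin{equation}\label{br1}
[f,g]_1=\dv(fg\,\Xi),\qquad [Y,f]_1=-[f,Y]_1=\frac1m\,f\dv(Y)\,\Xi
\end{equation}
for $f,g\in\N_0$ and $Y\in\N_1$. The bracket \eqref{br0} alone defines the known superalgebra $SKO(m,m+1;1)$.

We prove three results.
\begin{itemize}
\item[(1)] {\it $\N(m)$ is a simple linearly compact Lie superalgebra, and it is isomorphic to no superalgebra in Kac's list} (Theorem~\ref{main}).
\item[(2)] The simple filtered deformations of $SKO(m,m+1;\beta)$ are exactly those in Table~1 (Theorem~\ref{deform}).
\item[(3)] The superalgebra $\N(m)$ gives rise to a finite simple Lie conformal superalgebra in $m$ variables. It also gives rise to a finitely generated simple Lie conformal superalgebra of growth $m-1$ that contains every $\CB$ (Theorem~\ref{conformal}).
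\end{itemize}

\begin{table}[h]
\centering\small
\begin{tabular}{c|c|c|c}
\hline
$m\ge2$ & $\beta$ & Deformation & In Kac's list\\
\hline
any & any & $SKO(m,m+1;\beta)$ & yes\\
odd & $(m+2)/m$ & $SKO^\sim(m,m+1)$ & yes\\
even & $1$ & $\N(m)$ & no\\
\hline
\end{tabular}
\caption{Simple filtered deformations of $SKO(m,m+1;\beta)$}
\end{table}

Statement (1) contradicts the main theorem of \cite{K98}. We therefore also treat the case $m=2$ by a separate short computation that can be checked by hand. In that case the even part is $W_2$, and the odd part is a module of densities whose weight is a $2\times2$ Jordan block.

The closest earlier work is that of Cheng and Kac \cite{CK98}, who studied the filtered deformations needed in \cite{K98} and obtained the series $SHO^\sim$ and $SKO^\sim$. Like these two series, $\N(m)$ is obtained by adding a Grassmann monomial of high degree to an invariant density. This idea goes back to Kac's finite-dimensional superalgebras $\tilde S(n)$ \cite{K77}. Deformations of the odd contact family were also studied by Kochetkov \cite{Ko} and by Leites and Shchepochkina \cite{LS}, who found extra cocycles at special values of the parameter. To our knowledge, the simple superalgebras $\N(m)$ have not been recorded there or elsewhere. Our main tool, the odd Laplacian acting on semidensities, is taken from Koszul \cite{Kos} and Khudaverdian \cite{Kh}.

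We do not claim that adding $\N(m)$ makes Kac's list complete: statement (2) settles only the step of the classification that concerns $SKO(m,m+1;\beta)$. Also, our examples have at least two even variables, so they do not conflict with the one-variable classification in \cite{FK}.

Section~2 fixes notation and recalls Kac's list. Section~3 contains three lemmas, which construct $\N(m)$ and isolate a property of the listed superalgebras. Section~4 treats the case $m=2$ directly. Statements (1) and (2) are proved in Section~5, and statement (3) in Section~6.

\section{Preliminaries}

\subsection{Definitions}

The ground field is $\C$. Isomorphisms of linearly compact superalgebras are assumed to be continuous. We write $\E=\sum_i x_iD_i\in W_m$ for the Euler field.

\begin{defi}\rm
An even element $e$ of a linearly compact Lie superalgebra $\s$ is {\it diagonalizable} if the continuous dual of $\s$ is spanned by eigenvectors of $e$.
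\end{defi}

\begin{defi}\rm
Let $\g=\prod_{j\ge-d}\g_j$ be a graded linearly compact Lie superalgebra. A {\it filtered deformation} of $\g$ is a linearly compact Lie superalgebra $\s$ with a fundamental system of open subspaces $\s=\s_{(-d)}\supset\s_{(-d+1)}\supset\cdots$ such that $[\s_{(i)},\s_{(j)}]\subset\s_{(i+j)}$ and $\gr\s:=\prod_j\s_{(j)}/\s_{(j+1)}$ is isomorphic to $\g$ as a graded superalgebra.
\end{defi}

\begin{defi}\rm
A {\it Lie conformal superalgebra in $r$ variables} is a $\Z_2$-graded $\C[\pa_1,\dots,\pa_r]$-module $R$ with an even $\la$-bracket $R\otimes R\to R[\la_1,\dots,\la_r]$ that satisfies sesquilinearity in each variable, skew-symmetry and the Jacobi identity \cite{BDK,CCK}. It is {\it finite} if it is a finitely generated module. Its {\it annihilation superalgebra} is spanned by the coefficients of the series $a_\la=\sum_{n\in\Z_+^r}\frac{\la^n}{n!}a_{(n)}$, which depend linearly on $a\in R$ and satisfy
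\begin{equation}\label{ann}
(\pa_ia)_\la=-\la_ia_\la,\qquad [a_\la,b_\mu]=[a\,{}_\la\,b]_{\la+\mu}.
\end{equation}
For $r=1$, a finitely generated $R$ has {\it growth} $d$ if the submodule spanned by the products of at most $k$ generators has rank between two positive multiples of $k^d$.
\end{defi}

If $R$ is a free module, the axioms for $R$ are equivalent to the Lie superalgebra axioms for the bracket \eqref{ann}.

\subsection{Kac's list}

The main theorem of \cite{K98} asserts that every simple infinite-dimensional linearly compact Lie superalgebra is isomorphic to one of the following. We use the notation of \cite{CaK}, in which $S$, $SHO$ and $SKO$ stand for derived algebras.
$$
\begin{gathered}
W(m,n),\quad S(m,n),\quad H(m,n)\ (m\text{ even}),\quad K(m,n)\ (m\text{ odd}),\\
HO(m,m),\quad SHO(m,m),\quad SHO^\sim(m,m)\ (m\text{ even}),\\
KO(m,m+1),\quad SKO(m,m+1;\beta),\quad SKO^\sim(m,m+1)\ (m\text{ odd}),\\
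E(1,6),\quad E(3,6),\quad E(3,8),\quad E(4,4),\quad E(5,10).
\end{gathered}
$$
Each superalgebra $\s$ in this list consists of formal vector fields, and its first index $m$ is the number of even variables. Setting the odd variables equal to zero gives a continuous homomorphism $\pi$ from $\s_{\bar0}$ onto one of Cartan's simple Lie algebras $W_m,S_m,H_m,K_m$. The only isomorphisms among the latter are $W_1\cong K_1$ and $S_2\cong H_2$.

\subsection{The odd Laplacian}

In this subsection $m\ge2$ is arbitrary. Adjoin an odd variable $\xi_0$ and the complex powers of an even variable $u$, and put
$$
\cB=\bigoplus_{a\in\C}u^a\,\cO\otimes\Lambda(\xi_0,\xi_1,\dots,\xi_m),\qquad D_0=u\frac{\pa}{\pa u},\qquad \Delta=\sum_{i=0}^mD_i\frac{\pa}{\pa\xi_i}.
$$
Write $|P|$ for the parity of $P$ in the supercommutative algebra $\cB$. The operator $\Delta$ is odd, has order two, and satisfies $\Delta^2=0$. We call elements of $\ker\Delta$ {\it closed} and elements of $\Delta\cB$ {\it exact}.

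Regard $P\in\cB$ as a multiplication operator and put $\ell_P=[\Delta,P]$. The formula
\begin{equation}\label{schouten}
\begin{aligned}
{}[P,Q]&=(-1)^{|P|+1}[[\Delta,P],Q]\\
&=(-1)^{|P|+1}\big(\Delta(PQ)-\Delta(P)Q-(-1)^{|P|}P\Delta(Q)\big)
\end{aligned}
\end{equation}
defines the Schouten bracket. It makes $\cB$, with reversed parity, a Lie superalgebra \cite{Kos}. The identity $\Delta^2=0$ gives $[\Delta,\ell_P]=0$ and $[\ell_P,\ell_Q]=\ell_{[P,Q]}$.

We use two gradings on $\cB$.
\begin{itemize}
\item The {\it weight} is $1$ on $u,\xi_0,\dots,\xi_m$ and $0$ on the $x_i$. We write $\cB_w$ for the component of weight $w$. Both $\Delta$ and the bracket lower the weight by $1$.
\item The {\it degree} is $1$ on $x_i,\xi_i$ $(i\ge1)$, $2$ on $\xi_0$, and $0$ on $u$. Both $\Delta$ and the bracket lower the degree by $2$.
\end{itemize}
The algebra $\cB_0$ is the algebra of formal functions in the $x_i$ and the $m+1$ odd variables $\xi_i/u$, and $\cB_w=u^w\cB_0$. The Lie superalgebra $\cB_1$ acts on $\cB_0$ by vector fields and is the odd contact superalgebra $KO(m,m+1)$. Its principal grading is the degree minus $2$.

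To recover the usual notation, set $u=1$ and $\tau=\sum_{i\ge1}x_i\xi_i-2\xi_0$. Put
\begin{equation}\label{gamma}
\gamma=m(1+\beta)/2 .
\end{equation}
By the chain rule, in the coordinates $x_i,\xi_i,\tau$ the operator $u^{-\gamma}\Delta u^\gamma$ on $\cB_1$ becomes the $\beta$-divergence
$$
\sum_{i=1}^m\frac{\pa^2}{\pa x_i\pa\xi_i}+\Big(\sum_{i=1}^m\Big(x_i\frac{\pa}{\pa x_i}+\xi_i\frac{\pa}{\pa\xi_i}\Big)-m\beta\Big)\frac{\pa}{\pa\tau}.
$$
Its kernel is $SKO'(m,m+1;\beta)$. The derived algebra $SKO(m,m+1;\beta)$ has codimension one in this kernel if $\beta\in\{1,(m-2)/m\}$, and equals it otherwise \cite{K98,CaK}.

\section{Three technical lemmas}

The first lemma attaches a Lie superalgebra to every closed invertible density. For an even, closed, invertible element $\sigma\in\cB_\gamma$, define closed subspaces of $\cB_1$ by
$$
\s'(\sigma)=\{P\in\cB_1\mid\Delta(\sigma P)=0\},\qquad \s(\sigma)=\sigma^{-1}\Delta\cB_{\gamma+2}.
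$$

\begin{lemm}\label{L1}
\begin{itemize}
\item[{\rm(1)}] The classes of $\Xi\in\cB_m$ and $\xi_0\Xi\in\cB_{m+1}$ form a basis of $\ker\Delta/\Delta\cB$.
\item[{\rm(2)}] For $P,Q\in\s'(\sigma)$ we have
\begin{equation}\label{twisted}
[P,Q]=(-1)^{|P|+1}\sigma^{-1}\Delta(\sigma PQ).
\end{equation}
Hence $[\s'(\sigma),\s'(\sigma)]\subset\s(\sigma)\subset\s'(\sigma)$, and both subspaces are subalgebras.
\end{itemize}
\end{lemm}

\PF
(1) The operator $\Delta$ preserves the exponent $a$ of $u$, and $\Delta\xi_0+\xi_0\Delta=D_0$. So the components with $a\ne0$ are acyclic. The component with $a=0$ is the sum of two copies of $(\cO\otimes\Lambda,\dv)$, one of them multiplied by $\xi_0$. Each copy is the formal de Rham complex, with $\Xi$ corresponding to the constant function. Now apply the Poincar\'e lemma.

(2) Put $\Delta_\sigma=\sigma^{-1}\Delta\sigma$. Since $[[\Delta,P],Q]$ is a multiplication operator, it equals $[[\Delta_\sigma,P],Q]$. Apply the latter to $1$ and use $\Delta_\sigma1=\Delta_\sigma P=\Delta_\sigma Q=0$.
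\QED

By definition, $\s'(u^\gamma)=SKO'(m,m+1;\beta)$. By Lemma~\ref{L1}, the subalgebra $\s(u^\gamma)$ contains the derived algebra. It has codimension one if $\gamma\in\{m-1,m\}$ and codimension zero otherwise. Therefore
\begin{equation}\label{SKO}
\s(u^\gamma)=SKO(m,m+1;\beta).
\end{equation}
For odd $m$, the choice $\sigma=u^{m+1}+\xi_0\Xi$ gives $SKO^\sim(m,m+1)$, up to a rescaling of $u$ \cite{CK98,CaK}. The second lemma uses the other homology class.

\begin{lemm}\label{L2}
Let $m$ be even and $\sigma=u^m+\Xi$. Then $\s(\sigma)$ is isomorphic to $\N(m)$ with the bracket \eqref{br0}--\eqref{br1}. In particular, $\N(m)$ is a linearly compact Lie superalgebra, and it is a filtered deformation of $SKO(m,m+1;1)$.
\end{lemm}

\PF
The element $\sigma\in\cB_m$ is even and closed, and $\sigma^{-1}=u^{-m}-u^{-2m}\Xi$. By \eqref{twisted}, multiplication by $\sigma$ identifies $\s(\sigma)$ with $\Delta\cB_{m+2}$, equipped with the bracket
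\begin{equation}\label{FG}
[F,G]=(-1)^{|F|+1}\Delta(u^{-m}FG)+(-1)^{|F|}\Delta(u^{-2m}\,\Xi FG).
\end{equation}

Only the powers $u^a$ with integral $a\ge1$ occur in $\cB_{m+2}$. For $P,P'\in\cO\otimes\Lambda$, the element $u^a(P+\xi_0P')$ is closed if and only if $aP'=-\dv P$. For $P\in\N_k$ and $a=m+1-k$, put
$$
\widehat P=u^a\Big(P-\frac1a\,\xi_0\dv P\Big)=\frac1a\,\Delta(u^a\xi_0P).
$$
Then $P\mapsto\widehat P$ is a linear homeomorphism $\N(m)\to\Delta\cB_{m+2}$. Its inverse sets $\xi_0=0$ and $u=1$.

Let $Q\in\N_l$, $b=m+1-l$ and $c=a+b-m$. Then
$$
u^{-m}\widehat P\widehat Q=u^c\Big(PQ-\xi_0\Big(\frac1a\dv(P)\,Q+\frac{(-1)^k}{b}P\dv(Q)\Big)\Big).
$$
Applying $(-1)^{k+1}\Delta$ and setting $\xi_0=0$, $u=1$, we obtain \eqref{br0}.

For the second term of \eqref{FG}, note that
$$
\Xi\widehat f=u^{m+1}f\,\Xi,\qquad \Xi\widehat Y=-\frac1m\,u^m\xi_0\dv(Y)\,\Xi,\qquad \Xi\widehat P=0
$$
for $f\in\N_0$, $Y\in\N_1$ and $P\in\N_k$ with $k\ge2$. So this term equals $\Delta(u^2fg\,\Xi)$ on $(\widehat f,\widehat g)$. It equals $\frac1m\Delta(u\xi_0f\dv(Y)\,\Xi)$ on $(\widehat Y,\widehat f)$, and it vanishes on $(\widehat Y,\widehat{Y'})$ because $\xi_0^2=0$. This gives \eqref{br1}.

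Finally, the term of lowest degree in $\sigma$ is $u^m$, so $\gr\s(\sigma)=\s(u^m)$. By \eqref{gamma} and \eqref{SKO}, this is $SKO(m,m+1;1)$.
\QED

We record two special cases of the bracket. Define $\nu:\N(m)\to\N(m)$ by $\nu(f)=f\,\Xi$ for $f\in\N_0$ and $\nu(\N_k)=0$ for $k\ge1$. Let $\mathcal L_Y$ denote the Lie derivative of polyvector fields. For $Y\in\N_1$, $P\in\N_k$ and $f\in\N_0$ we have
\begin{align}
[Y,P]&=\mathcal L_YP+\frac1m\dv(Y)\big((k-1)P+\nu(P)\big),\label{YP}\\
[P,f]_0&=(-1)^{k+1}\Big(\sum_{i=1}^mD_i(f)\frac{\pa P}{\pa\xi_i}-\frac{f\dv P}{m+1-k}\Big).\label{Pf}
\end{align}
Also $[\N_k,\N_l]_0\subset\N_{k+l-1}$ and $[\N_k,\N_l]_1\subset\N_{k+l-1+m}$. Hence $\N_1=W_m$ is a subalgebra, and the even part of $\N(m)$ is
\begin{equation}\label{even}
\N(m)_{\bar0}=W_m\ltimes\mathfrak k,\qquad \mathfrak k=\N_3\oplus\N_5\oplus\cdots\oplus\N_{m-1},
\end{equation}
where $\mathfrak k$ is a nilpotent ideal. We denote the projection $\N(m)_{\bar0}\to W_m$ also by $\pi$.

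The third lemma gives the property that will separate Kac's list from $\N(m)$.

\begin{lemm}\label{L3}
Let $\s$ be a superalgebra in Kac's list such that $\pi(\s_{\bar0})=W_m$ with $m$ even. Then $\s$ has a diagonalizable even element $e$ with $\pi(e)=\E$.
\end{lemm}

\PF
The image of $\pi$ is $S_m$ or $H_m$ for $S(m,0)$, $H(m,n)$, $SHO(m,m)$, $SHO^\sim(m,m)$ and $SKO(m,m+1;-1)$. The table below contains all other members of the list with $m$ even.
\begin{center}\small
\begin{tabular}{l|l}
\hline
$\s$ & $e$\\
\hline
$W(m,n)$ & $\E$\\
$S(m,n)$, $n\ge1$ & $\E+m\,\xi_1\,\pa/\pa\xi_1$\\
$HO(m,m)$ & $\E-\sum_i\xi_i\,\pa/\pa\xi_i$\\
$KO(m,m+1)$ & $\sum_{i\ge1}x_i\xi_i\in\cB_1$\\
$SKO(m,m+1;\beta)$, $\beta\ne-1$ & $\sum_{i\ge1}x_i\xi_i-\frac m\gamma\xi_0\in\cB_1$\\
$E(4,4)$ & $\E\in W_4=E(4,4)_{\bar0}$\\
\hline
\end{tabular}
\end{center}
The element in the fifth row lies in $\s(u^\gamma)$, because $u^\gamma e=\gamma^{-1}\Delta(u^\gamma\xi_0\sum_{i\ge1}x_i\xi_i)$. In the first three rows, $e$ acts diagonally on monomial vector fields. In the next two rows, it acts diagonally on the monomials of $\cB_1$. The odd part of $E(4,4)$ consists of $1$-forms twisted by a power of the volume form, and $\E$ acts diagonally on its monomials as well.
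\QED

\section{The case of two variables}

This section gives an independent verification of the Jacobi identity in $\N(2)$, and shows how $\N(2)$ sits in a known family. Let $m=2$. For $f\in\cO$ put $\Hm_f=D_1(f)D_2-D_2(f)D_1$, so that $\Hm_f=\dv(f\,\Xi)$.

Let $A$ be a complex $2\times2$ matrix of trace $-1$. Let $\g(A)$ be the superspace with even part $W_2$ and odd part $\cO^2$. Use the usual bracket on $W_2$, and put
\begin{equation}\label{gA}
[Y,v]=Y(v)+\dv(Y)Av,\qquad [v,v]=4\,(h_2\Hm_{v_1}-h_1\Hm_{v_2}),\quad\text{where }h=Av.
\end{equation}
The bracket of two different odd elements is obtained by polarization.

\begin{prop}\label{two}
For every such $A$, the superalgebra $\g(A)$ is a Lie superalgebra. The map $(f,g)\mapsto f+g\,\Xi$ identifies $\g(J)$ with $\N(2)$, where
$$
J=\frac12\begin{pmatrix}-1&0\\1&-1\end{pmatrix}.
$$
\end{prop}

\PF
Since $\dv$ is a $1$-cocycle on $W_2$, the first formula in \eqref{gA} defines a $W_2$-module. Put $Z=h_2\Hm_{v_1}-h_1\Hm_{v_2}$. We must check that $v\mapsto Z$ is equivariant and that $[Z,v]=0$.

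The $\cO$-linear map $\Hm_f\mapsto df$ identifies $W_2$ with the space of $1$-forms on which $Y$ acts by $\mathcal L_Y-\dv Y$. It sends $Z$ to $\theta=\det(dv,Av)$. Put $\delta=\dv Y$. The variation of $\theta$ in the direction $Y(v)+\delta Av$ is
$$
\mathcal L_Y\theta+\det(Av,Av)\,d\delta+\delta\big(\det(A\,dv,Av)+\det(dv,A^2v)\big)=\mathcal L_Y\theta+\operatorname{tr}(A)\,\delta\,\theta .
$$
As $\operatorname{tr}A=-1$, this proves equivariance.

Next, put $j=\Hm_{v_1}(v_2)$. Then $Z(v)=j\,Av$ and
$$
\dv Z=\Hm_{v_1}(h_2)-\Hm_{v_2}(h_1)=\operatorname{tr}(A)\,j=-j .
$$
Hence $[Z,v]=j\,Av-j\,Av=0$.

Finally, let $v=f+g\,\Xi\in\N(2)$. Formula \eqref{YP} gives $[Y,v]=Y(v)+\dv(Y)Jv$. Formulas \eqref{br1} and \eqref{Pf} give $[v,v]=2f\Hm_f+2(f\Hm_g-g\Hm_f)$. These agree with \eqref{gA} for $A=J$.
\QED

\begin{rema}\rm
For $\gamma\ne0,1$, the diagonal matrix $A=\operatorname{diag}(-1/\gamma,\,-1+1/\gamma)$ gives $SKO(2,3;\beta)$. The two eigenvalues meet at $\beta=1$. There are two conjugacy classes of matrices with this double eigenvalue: the scalar matrix, which gives $SKO(2,3;1)$, and the Jordan block, which gives $\N(2)$. The Euler field acts on $\cO^2/(x_1,x_2)\cO^2$ by the matrix $2A$, so it is not diagonalizable in $\N(2)$.
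\end{rema}

\section{Classification theorems}

\subsection{The superalgebras $\N(m)$}

\begin{theo}\label{main}
For every even $m\ge2$, the linearly compact Lie superalgebra $\N(m)$ is simple and is not isomorphic to any superalgebra in Kac's list. The superalgebras $\N(m)$ are pairwise non-isomorphic.
\end{theo}

We first prove simplicity, in a form that also covers the needs of Section~6. We then show that the conclusion of Lemma~\ref{L3} fails for $\N(m)$. For $1\le r\le m$, put
$$
\cF_r=\C[x_1,\dots,x_r,e^{\pm x_{r+1}},\dots,e^{\pm x_m}]\subset\cO .
$$
Let $\cF$ be $\cO$ or one of the $\cF_r$. The bracket is a bidifferential operator with constant coefficients, so $\N(\cF)=\cF\otimes\Lambda$ is a subalgebra of $\N(m)$.

\begin{lemm}\label{simple}
\begin{itemize}
\item[{\rm(1)}] If $0\ne P\in\cF\otimes\Lambda^k$ and $k\ge1$, then $[P,f]_0\ne0$ for some $f\in\cF$.
\item[{\rm(2)}] The Lie superalgebra $\N(\cF)$ is simple.
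\end{itemize}
\end{lemm}

\PF
(1) Suppose that $[P,\cF]_0=0$. Taking $f=1$ in \eqref{Pf} gives $\dv P=0$. Taking $f=x_i$ or $f=e^{x_i}$ then gives $\pa P/\pa\xi_i=0$ for all $i$. So $P=0$.

(2) Let $I$ be a nonzero ideal. Let $I_k\subset\cF\otimes\Lambda^k$ be the space of $\N_k$-components of the elements of $I\cap\bigoplus_{l\ge k}\N_l$. Since $[\,\cdot,\cdot\,]_1$ contributes only to higher components, $\bigoplus_kI_k$ is a nonzero ideal for the bracket $[\,\cdot,\cdot\,]_0$. By (1), there is $0\ne f\in I_0$.

By \eqref{Pf}, the space $I_1$ contains
$$
[g\xi_1\xi_2,f]_0=\frac{f}{m-1}\big(D_1(g)\xi_2-D_2(g)\xi_1\big)-g\big(D_1(f)\xi_2-D_2(f)\xi_1\big)
$$
for every $g\in\cF$. This element cannot vanish for both $g=1$ and $g=x_1$. So $I_1$ is a nonzero ideal of the Lie algebra $\bigoplus_i\cF D_i$. This Lie algebra is simple, because $\cF$ has no nonzero proper ideal stable under all the $D_i$ \cite{P}.

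Thus $\xi_1\in I_1$. Since $[\xi_1,P]_0=D_1P$ and $D_1\cF=\cF$, we obtain $I_k=\cF\otimes\Lambda^k$ for all $k$. Hence $I=\N(\cF)$.
\QED

Let $\N^{(j)}$ be the space of elements of $\N(m)$ whose coefficients are homogeneous polynomials of degree $j+1$ in $x$. Each term of \eqref{br0} and \eqref{br1} contains exactly one derivative in $x$. So $\N(m)=\prod_{j\ge-1}\N^{(j)}$ is a grading with finite-dimensional components. Let $\mathsf d$ be the derivation acting on $\N^{(j)}$ as multiplication by $j$. By \eqref{YP},
\begin{equation}\label{adE}
\ad\E=\mathsf d+\nu .
\end{equation}

\begin{lemm}\label{jordan}
Let $e\in\N(m)_{\bar0}$ be such that $\pi(e)$ is the image of $\E$ under a continuous automorphism of $W_m$. Then $e$ is not diagonalizable.
\end{lemm}

\PF
Every continuous automorphism of $W_m$ is induced by a change of coordinates \cite{R}, and linear changes fix $\E$. So $\pi(e)=\exp(\ad Z)\E$ for some $Z\in W_m$ vanishing to second order at the origin. Regard $Z$ as an element of $\N_1$. It lies in $\prod_{j\ge1}\N^{(j)}$, so $\exp(\ad Z)$ is an automorphism of $\N(m)$. We may therefore assume that
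$$
e=\E+w,\qquad w=w_3+w_5+\cdots+w_{m-1},\quad w_l\in\N_l .
$$

For $z\in\N_l$ with $l\ge3$ odd, the derivation $\ad z$ is nilpotent. By \eqref{adE}, the automorphism $\exp(\ad z)$ replaces $w_l$ by $w_l-\mathsf d z$ and leaves the lower components of $e$ unchanged. The operator $\mathsf d$ is invertible on $\prod_{j\ne0}\N^{(j)}$. Treating $l=3,5,\dots,m-1$ in turn, we may therefore assume that $w\in\N^{(0)}$.

Now $\ad e=\mathsf d+(\nu+\ad w)$. The operator $\nu+\ad w$ preserves every $\N^{(j)}$. It is nilpotent, because it maps $\N_k$ into $\bigoplus_{l>k}\N_l$. So if $e$ is diagonalizable, then $\nu+\ad w=0$.

Suppose that $w\ne0$, and let $w_l$ be its lowest nonzero component. For $f\in\N_0$ we have $\nu(f)\in\N_m$ and $l-1<m$. So the $\N_{l-1}$-component of $(\nu+\ad w)f$ is $[w_l,f]_0$. By Lemma~\ref{simple}(1), this is nonzero for some $f$, a contradiction. Hence $w=0$, and then $\nu=0$, which is false.
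\QED

\noindent{\it Proof of Theorem~\ref{main}.}\ \
Lemmas~\ref{L2} and \ref{simple} show that $\N(m)$ is a simple linearly compact Lie superalgebra. By \eqref{even}, the only simple quotient of its even part is $W_m$. In particular, $\N(m)$ determines $m$.

Suppose that $\varphi:\s\to\N(m)$ is an isomorphism, with $\s$ in Kac's list. Then $\pi(\s_{\bar0})$ is a simple quotient of $\N(m)_{\bar0}$. So $\pi(\s_{\bar0})=W_m$, and $\varphi$ induces a continuous automorphism $\alpha$ of $W_m$ with $\pi\varphi=\alpha\pi$. Let $e$ be the element given by Lemma~\ref{L3}. Then $\varphi(e)$ is diagonalizable and $\pi(\varphi(e))=\alpha(\E)$. This contradicts Lemma~\ref{jordan}.
\QED

Taking $\cF=\cF_m=\C[x_1,\dots,x_m]$ in Lemma~\ref{simple}, we also obtain a graded version.

\begin{coro}
For even $m\ge2$, the superalgebra $\bigoplus_{j\ge-1}\N^{(j)}$ is a simple $\Z$-graded Lie superalgebra of depth one, with $\dim\N^{(j)}=2^m\binom{j+m}{m-1}$. Its completion is not in Kac's list.
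\end{coro}

\subsection{Filtered deformations}

We now show that $\N(m)$ is the only superalgebra missing from the corresponding step of the classification.

\begin{theo}\label{deform}
Let $m\ge2$ and $\beta\in\C$. Let $\g$ be $SKO(m,m+1;\beta)$ or $SKO'(m,m+1;\beta)$, with the principal grading. Every simple filtered deformation $\s$ of $\g$ is isomorphic to one of the following:
\begin{itemize}
\item[{\rm(1)}] $SKO(m,m+1;\beta)$;
\item[{\rm(2)}] $SKO^\sim(m,m+1)$, where $m$ is odd and $\beta=(m+2)/m$;
\item[{\rm(3)}] $\N(m)$, where $m$ is even and $\beta=1$.
\end{itemize}
\end{theo}

\PF
We use Blattner's realization theorem \cite{Bl}, whose proof applies equally to superalgebras, in the following form. The superalgebra $\s$ acts faithfully and transitively by formal vector fields on $\s/\s_{(0)}$, with isotropy subalgebra $\s_{(0)}$. Suppose that $\s$ also acts, compatibly with the Leibniz rule, on a free module of finite rank over the formal functions. Then this module is coinduced from its fibre at the origin. In particular, evaluation at the origin identifies its $\s$-invariants with the $\s_{(0)}$-invariants of the fibre.

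\begin{clai}
We may assume that $\s$ is a closed subalgebra of $\cB_1$, with the induced filtration, and that $\gr\s=\g$.
\end{clai}

The space $\s/\s_{(0)}$ has dimension $(m|m+1)$, and $\s$ preserves the distribution defined by $\s_{(-1)}/\s_{(0)}$. This is an odd contact distribution, because $\g_{-2}$ has dimension $(0|1)$ and the bracket $\g_{-1}\times\g_{-1}\to\g_{-2}$ is nondegenerate. By the Darboux theorem, $\s$ embeds in $KO(m,m+1)$. The two filtrations of $\s$ agree, since both are determined by their terms of index $-1$ and $0$. Finally, $KO(m,m+1)$ is the full prolongation of its negative part \cite{CK99}. So a graded automorphism turns the induced embedding of $\g$ into the standard one.

\begin{clai}
There is an even closed element $\sigma\in\cB_\gamma$, with constant term $u^\gamma$, that is invariant under all $\ell_P$, $P\in\s$.
\end{clai}

The operators $\ell_P$ act on $\cB_\gamma=u^\gamma\cB_0$ compatibly with the Leibniz rule. An element $P\in\s_{(0)}$ acts on the fibre at the origin by the constant term of $u^{-\gamma}\Delta(u^\gamma P)$. This depends only on the degree $2$ component of $P$. That component lies in $\g\subset\s'(u^\gamma)$, so the action on the fibre is zero. Hence there is an even invariant $\sigma$ with constant term $u^\gamma$.

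The element $\Delta\sigma\in\cB_{\gamma-1}$ is also invariant, since $[\Delta,\ell_P]=0$. It is odd, so it vanishes at the origin. Therefore $\Delta\sigma=0$.

\begin{clai}
After applying an automorphism of $\cB_1$ that acts trivially on $\gr\cB_1$, we may assume that $\sigma=u^\gamma+h$ with $h\in\C\,\Xi+\C\,\xi_0\Xi$.
\end{clai}

Write $\sigma=u^\gamma+\sum_{j\ge1}\sigma_j$, where $\sigma_j$ has degree $j$. Each $\sigma_j$ is closed. By Lemma~\ref{L1}(1), we can write $\sigma_j=h_j+\Delta(u^\gamma P)$, where $h_j\in\C\,\Xi+\C\,\xi_0\Xi$ and $P\in\cB_1$ has degree $j+2$ and $|P|=1$.

The operator $\ell_P$ commutes with $\Delta$, raises the degree by $j$, and sends $u^\gamma$ to $\Delta(u^\gamma P)$. Replace $\s$ by $\exp(-\ad P)\s$ and $\sigma$ by $\exp(-\ell_P)\sigma$. This replaces $\sigma_j$ by $h_j$ and does not change the lower components. Doing this for $j=1,2,\dots$ gives a convergent product of automorphisms, and Claim~3 follows.

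\medskip
Since $\sigma$ is closed, $\ell_P\sigma=\Delta(P\sigma)$. So $\s\subset\s'(\sigma)$. As $\s$ is simple, Lemma~\ref{L1}(2) gives $\s\subset\s(\sigma)$. On the other hand, $\gr\s(\sigma)=\s(u^\gamma)\subset\g=\gr\s$ by \eqref{SKO}. Both subalgebras are closed subspaces, so $\s=\s(\sigma)$.

If $h=0$, we are in case (1). Suppose that $h\ne0$. As $h$ is even and has weight $\gamma$, there are two possibilities:
\begin{itemize}
\item $h\in\C\,\xi_0\Xi$, $m$ is odd and $\gamma=m+1$;
\item $h\in\C\,\Xi$, $m$ is even and $\gamma=m$.
\end{itemize}
The automorphisms $u^a\mapsto e^{ta}u^a$ of $\cB$ commute with $\Delta$ and fix $h$. Using them, we can make $\sigma$ proportional to $u^{m+1}+\xi_0\Xi$ or to $u^m+\Xi$, respectively. By \eqref{gamma} and Lemma~\ref{L2}, these are cases (2) and (3).
\QED

\section{Conformal superalgebras of Block type}

Let $m\ge2$ be even and $1\le r\le m$. Put $V=\C[e^{\pm x_{r+1}},\dots,e^{\pm x_m}]\otimes\Lambda$. For $\la\in\C^r$, write $e^{\la x}=e^{\la_1x_1+\cdots+\la_rx_r}$. For $a,b\in V$ we have, in $\N(m)$,
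$$
[e^{\la x}a,\,e^{\mu x}b]=e^{(\la+\mu)x}\,c_{a,b}(\la,\mu)
$$
with a polynomial $c_{a,b}\in V[\la,\mu]$. Define
$$
R(m,r)=\C[\pa_1,\dots,\pa_r]\otimes V,\qquad [a\,{}_\la\,b]=c_{a,b}(\la,-\la-\pa),
$$
and extend the $\la$-bracket by sesquilinearity. Then \eqref{ann} holds with $a_\la=e^{\la x}a$. So $R(m,r)$ is a Lie conformal superalgebra in $r$ variables, and its annihilation superalgebra is the dense subalgebra $\N(\cF_r)$ of $\N(m)$.

\begin{theo}\label{conformal}
\begin{itemize}
\item[{\rm(1)}] Each $R(m,r)$ is simple.
\item[{\rm(2)}] The superalgebra $R(m,m)$ is finite, of rank $2^m$. Its completed annihilation superalgebra is $\N(m)$, which is not in Kac's list.
\item[{\rm(3)}] The superalgebra $R(m,1)$ is finitely generated and has growth $m-1$. It contains $\CB$ for every $p\ne0$, and it has no nontrivial finite conformal module.
\end{itemize}
\end{theo}

\PF
For $s,t\in\C^m$ and $b\in\Lambda^k$, formula \eqref{YP} reads
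\begin{equation}\label{Cij}
\begin{gathered}
{}[e^{s\cdot x}\xi_j,\,e^{t\cdot x}b]=e^{(s+t)\cdot x}\Big(t_j+\sum_is_iC_{ij}\Big)b,\\
C_{ij}\,b=-\xi_j\frac{\pa b}{\pa\xi_i}+\frac{\delta_{ij}}m\big((k-1)b+\nu(b)\big).
\end{gathered}
\end{equation}
The operator $C_{jj}$ is triangular in the monomial basis of $\Lambda$, and its eigenvalues lie in the interval $[-1,1)$.

(1) Let $I$ be a nonzero ideal of $R=R(m,r)$. The coefficients $a_{(n)}$ with $a\in I$ span an ideal of $\N(\cF_r)$. This ideal is nonzero because $R$ is a free module, so it is all of $\N(\cF_r)$ by Lemma~\ref{simple}. These coefficients map $R$ into $I$. Hence $I$ contains all coefficients of all $\la$-brackets of $R$. By \eqref{Cij}, the coefficient of $\la_1$ in $[\xi_1\,{}_\la\,b]$ is $(C_{11}-1)b$ for $b\in V$. Since $C_{11}-1$ is invertible, $I=R$.

(2) For $r=m$ we have $V=\Lambda$. Now use Theorem~\ref{main}.

(3) For $n=(n_2,\dots,n_m)\in\Z^{m-1}$, put $R_n=\C[\pa]\otimes e^{n\cdot x}\Lambda$. These submodules form a grading of $R(m,1)$, and each has rank $2^m$. By \eqref{Cij}, for $j\ge2$ and $b\in\Lambda$,
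$$
[(e^{\pm x_j}\xi_j)\,{}_\la\,(e^{n\cdot x}b)]\big|_{\la=0}=e^{n\cdot x\pm x_j}\,(n_j\pm C_{jj})\,b .
$$
The operator $n_j\pm C_{jj}$ is invertible when $|n_j|\ge2$. So $R(m,1)$ is generated by the $R_n$ with $\max_j|n_j|\le2$. The products of at most $k$ of these generators span a submodule that contains every $R_n$ with $\sum_j|n_j|\le k$. This submodule lies in the sum of the $R_n$ with $\max_j|n_j|\le2k$. Hence the growth is $m-1$.

Put $X_i=e^{ix_2}\xi_1$, $Y_i=e^{ix_2}\xi_2$ and $L_i=-(i+p)X_i-\pa Y_i$. The $L_i$ are linearly independent over $\C[\pa]$, and $(L_i)_\la$ is the vector field $e^{\la x_1+ix_2}\big(\la D_2-(i+p)D_1\big)$. Computing the commutator of two such fields gives
$$
[(L_i)_\la,(L_j)_\mu]=\big((j+p)\la-(i+p)\mu\big)(L_{i+j})_{\la+\mu}.
$$
With $\mu=-\la-\pa$, this is \eqref{block}. So the $L_i$ with $i\in\Z_+$ span a copy of $\CB$ over $\C[\pa]$.

By \cite[Lemma~3.1]{SXY}, the elements $L_i$ with $i\gg0$ act trivially on any given finite conformal $\CB$-module. Thus every finite conformal $R(m,1)$-module has a nonzero kernel, and it is trivial by (1).
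\QED

We end by writing out the case of linear growth. The superalgebra $R(2,1)$ has a $\C[\pa]$-basis consisting of the even elements $X_i,Y_i$ and the odd elements $G_i=e^{ix_2}$, $Q_i=e^{ix_2}\Xi$, where $i\in\Z$. By \eqref{Cij} and Proposition~\ref{two}, its $\la$-brackets are
$$
\begin{aligned}
{}[X_i\,{}_\la\,X_j]&=-(\pa+2\la)X_{i+j}, &\quad [X_i\,{}_\la\,Y_j]&=-(\pa+\la)Y_{i+j}-iX_{i+j},\\
[Y_i\,{}_\la\,Y_j]&=(j-i)Y_{i+j}, & [Q_i\,{}_\la\,Q_j]&=0,\\
[X_i\,{}_\la\,Q_j]&=-(\pa+\tfrac32\la)Q_{i+j}, & [X_i\,{}_\la\,G_j]&=-(\pa+\tfrac32\la)G_{i+j}+\tfrac12\la Q_{i+j},\\
[Y_i\,{}_\la\,Q_j]&=(j-\tfrac i2)Q_{i+j}, & [Y_i\,{}_\la\,G_j]&=(j-\tfrac i2)G_{i+j}+\tfrac i2Q_{i+j},\\
[G_i\,{}_\la\,G_j]&=-\pa Y_{i+j}-(i+j)X_{i+j}, & [Q_i\,{}_\la\,G_j]&=(\pa+2\la)Y_{i+j}+(j-i)X_{i+j}.
\end{aligned}
$$

\begin{coro}
These $\la$-brackets define a finitely generated simple Lie conformal superalgebra of linear growth that contains every $\CB$. The element $-X_0$ generates a Virasoro conformal subalgebra, and its conformal weight operator acts on each space $\C G_j+\C Q_j$ as a Jordan block with eigenvalue $\frac32$.
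\end{coro}

\end{document}
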